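\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\e{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\dd{\,\mathrm{d}}
\def\HS{\mathrm{HS}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}

\title[Level statistics in a periodic potential]{Level statistics in a periodic potential: Poisson pair correlation for almost every quasi-momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the eigenvalues of a periodic Schr\"odinger operator have the pair correlation of a Poisson process for almost every quasi-momentum, as predicted by the Berry-Tabor conjecture. The result holds for every lattice and every smooth potential in any dimension $d\geq 2$. In dimensions two and three it holds for every potential in $L^p$ with $p>d/2$, which includes crystals with Coulomb singularities. Earlier theorems for flat tori concern the free particle, and in dimension $d\geq3$ require the lattice to be special or generic. The proof combines localisation in momentum, a variance bound for theta series with variable amplitude, and a mean square estimate for the spectral shift function.
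\end{abstract}

\maketitle

\section{Introduction}

The statistics of energy levels on the scale of their mean spacing reflect the dynamics of the underlying classical system. Berry and Tabor \cite{BT} conjectured that, for a generic system with integrable classical limit, they are those of a Poisson process. An electron in a crystal is a basic test case. Computed band structures show random matrix statistics at moderate energies \cite{MCAJ}. In the high-energy limit, on the other hand, the classical motion becomes the integrable geodesic flow on a flat torus, and one expects Poisson statistics for typical quasi-momenta.

We consider here the two-point form of this conjecture. On flat tori it has been proved for the free particle in the following cases:
(a) for almost every flat metric \cite{Sarnak,VK1,VK2} and almost every rectangular torus \cite{BL};
(b) in dimension two, under Diophantine conditions on the metric or the quasi-momentum \cite{EMM,M03,MM}, see also \cite{LMW,SV} for rates;
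(c) for the cubic lattice in any dimension, with Diophantine quasi-momentum \cite{M02};
(d) for Diophantine boxes in dimension three \cite{KMW}.
Lutsko \cite{Lutsko} has recently treated the three-particle Sutherland model. In all these examples the eigenvalues are the values of an explicit quadratic polynomial at integer points.

The present paper deals with an arbitrary lattice and an arbitrary potential, where no such formula is available. Two difficulties arise. Firstly, a smooth potential of mean zero moves a typical eigenvalue $\lambda$ by about $\lambda^{-1}$, while the mean spacing is of order $\lambda^{1-d/2}$. For $d\geq5$ the free levels are therefore completely reshuffled. Secondly, perturbation theory \cite{FKT,Friedlander,Karpeshina} gives simple expansions only for the non-resonant eigenvalues; see \cite{BLM} for the others. The resonant eigenvalues have density zero, but a set of density zero can change the pair correlation if it clusters.

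Let $d\geq2$, and let $\cL\subset\RR^d$ be a lattice with dual lattice $\Lambda$. By scaling we may assume that both have covolume one. Put $\e(z)=\exp(2\pi\ii z)$. For a real $\cL$-periodic potential $V$ and a quasi-momentum $\alpha\in\RR^d/\Lambda$, consider the operator
\begin{equation}
H_\alpha=-\frac{1}{4\pi^2}\Delta+V
\end{equation}
on functions satisfying $f(x+k)=\e(\alpha\cdot k)f(x)$ for all $k\in\cL$. If $V\in L^p(\RR^d/\cL)$ with $p>d/2$, then $V$ has relative form bound zero, uniformly in $\alpha$, and $H_\alpha$ is defined as a form sum. Its eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ obey Weyl's law
\begin{equation}\label{weyl}
N_V(E):=\#\{j:\lambda_j<E\}\sim\omega_dE^{d/2}\qquad(E\to\infty),
\end{equation}
uniformly in $\alpha$, where $\omega_d$ is the volume of the unit ball. The numbers $X_j=\omega_d\max(\lambda_j,0)^{d/2}$ thus have mean spacing one. We say that $H_\alpha$ has \emph{Poisson pair correlation} if, for all $a<b$,
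\begin{equation}\label{ppc}
\lim_{X\to\infty}\frac1X\,\#\{(j,k):j\neq k,\ X_j\leq X,\ X_j-X_k\in[a,b]\}=b-a .
\end{equation}

We prove the following two theorems.

\begin{thm}\label{thm:smooth}
Let $d\geq2$, let $\cL$ be any lattice, and let $V\in C^\infty(\RR^d/\cL)$ be real. Then $H_\alpha$ has Poisson pair correlation for Lebesgue almost every $\alpha$.
\end{thm}

\begin{thm}\label{thm:rough}
Let $d\in\{2,3\}$, let $\cL$ be any lattice, and let $V\in L^p(\RR^d/\cL)$ be real, with $p>d/2$. Then $H_\alpha$ has Poisson pair correlation for Lebesgue almost every $\alpha$.
\end{thm}

Theorem \ref{thm:rough} allows local singularities $|x|^{-s}$ with any $s<2$, and in particular Coulomb singularities. For $d=3$ the range of $p$ is optimal up to the endpoint, since for $p<3/2$ the quadratic form of $H_\alpha$ need not be bounded below. Some quasi-momenta must be excluded, as the example $\cL=\ZZ^d$, $V=0$, $\alpha=0$ shows. Unlike the results (b)--(d), our theorems do not give an explicit Diophantine condition. We make no claim about higher correlations or the gap distribution.

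The passage to singular potentials rests on the next estimate, which may be of independent interest. Let $V_{\leq L}$ and $V_{>L}$ denote the parts of the Fourier series $V(x)=\sum_{v\in\Lambda}\hat V(v)\e(v\cdot x)$ with $|v|\leq L$ and $|v|>L$.

\begin{thm}\label{thm:shift}
Let $V$ be as in Theorem \ref{thm:rough}, with $\hat V(0)=0$, and let $0<\kappa<1$. Put $U=0$ if $d=2$, and $U=V_{\leq R^\kappa}$ if $d=3$. Then there is $c>0$ such that, as $R\to\infty$,
\begin{equation}
\frac1{R^2}\int_{\RR^d/\Lambda}\int_{R^2}^{9R^2}|N_V(E)-N_U(E)|^2\dd E\dd\alpha\ll R^{-c}.
\end{equation}
\end{thm}

Implied constants may depend on $\cL$, $V$, fixed exponents and fixed test functions, but never on $R$ or $\alpha$. We write $O(R^{-\infty})$ for a quantity which is $O(R^{-n})$ for every $n$, and $f\lesssim g$ if $f\ll g\,(\log R)^C$ for some constant $C$.

As in Marklof's work \cite{M03,M02}, we express the pair correlation as the mean square of a theta series. Theta series were combined with Floquet-Bloch theory for a non-zero potential, and averaged over $\alpha$, by Griffin and Marklof \cite{GM}. Fourier expansion in $\alpha$ goes back to Kendall \cite{Kendall}, and the use of a variance bound follows Sarnak \cite{Sarnak}. Our main observation is that the whole effect of a smooth potential, resonances included, can be absorbed in an amplitude which oscillates slowly as a function of the momentum. This is a consequence of Bourgain's separation lemma \cite{Bourgain}, extended to all lattices by Berti and Maspero \cite{BM}. No expansion of individual eigenvalues is required. Theorem \ref{thm:shift} uses the Birman-Schwinger principle and an estimate in the spirit of Wegner \cite{Wegner}.

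Section \ref{sec:measures} reduces \eqref{ppc} to the convergence of a sequence of measures. Localisation in momentum is proved in Section \ref{sec:local}. The theta series is introduced in Section \ref{sec:theta} and its mean and variance are estimated in Section \ref{sec:variance}, which yields Theorem \ref{thm:smooth} in Section \ref{sec:smooth}. Sections \ref{sec:shift}--\ref{sec:moments} contain the bounds for the spectral shift, and the proofs of Theorems \ref{thm:shift} and \ref{thm:rough} are completed in Section \ref{sec:singular}. Some elementary lattice point estimates are collected in the appendix.

\section{Pair correlation measures}\label{sec:measures}

In the orthonormal basis $\e(\xi\cdot x)$, $\xi\in\Lambda+\alpha$, the operator $H_\alpha$ has the matrix $|\xi|^2\delta_{\xi\xi'}+\hat V(\xi-\xi')$. Sums over $\xi$ will always run over $\Lambda+\alpha$, so that
\begin{equation}\label{unfold}
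\int_{\RR^d/\Lambda}\sum_\xi F(\xi)\dd\alpha=\int_{\RR^d}F(\xi)\dd\xi .
\end{equation}
For $v\in\Lambda$ we put
\begin{equation}
x_v(\xi)=|\xi+v|^2-|\xi|^2=2\xi\cdot v+|v|^2 .
\end{equation}

The parameter $R$ is always assumed to be large. Let
\[
\eta=R^{2-d},\qquad I=(1,9),\qquad \varrho(s)=\tfrac d2\,\omega_d\,s^{d/2-1}.
\]
Define measures on $I\times\RR$ by
\begin{align}
\cM_R^V(F)&=R^{-d}\sum_{j,k}F\Big(\frac{\lambda_j}{R^2},\frac{\lambda_j-\lambda_k}{\eta}\Big),\\
\cM(F)&=\int_I F(s,0)\varrho(s)\dd s+\int_I\int_\RR F(s,y)\varrho(s)^2\dd y\dd s .
\end{align}
Convergence of such measures means convergence for every $F\in C_c(I\times\RR)$, as $R\to\infty$ \emph{through the powers of $2$}. In this section $\alpha$ is fixed.

\begin{lem}\label{lem:unfolding}
If $\cM^V_R\to\cM$, then \eqref{ppc} holds.
\end{lem}

\begin{proof}
By \eqref{weyl} the terms $j=k$ converge to the first part of $\cM$. The terms $j\ne k$ therefore converge to $\varrho(s)^2\dd s\dd y$. Suppose that $\lambda_j=R^2s$ with $s\in[2,8]$, and $\lambda_j-\lambda_k=\eta y$. If one of $y$ and $X_j-X_k$ is bounded, then so is the other, and $X_j-X_k=\varrho(s)y+O(R^{-d})$. Hence the number of pairs $j\neq k$ with $2R^2<\lambda_j\leq s_0R^2$ and $X_j-X_k\in[a,b]$ is
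\[
(b-a)R^d\int_2^{s_0}\varrho(s)\dd s+o(R^d).
\]
By monotonicity this is uniform in $s_0\in[2,8]$. The intervals $(2R^2,8R^2]$ tile a half-line, and summation gives \eqref{ppc}.
\end{proof}

\begin{lem}\label{lem:compare}
Let $U_R$ be potentials with $\cM_R^{U_R}\to\cM$. Then $\cM^V_R\to\cM$, provided that either
\begin{enumerate}
\item[(i)] $\|V-U_R\|_\infty=o(\eta)$, or
\item[(ii)] $R^{-2}\int_{R^2}^{9R^2}|N_V(E)-N_{U_R}(E)|^2\dd E\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (i) every eigenvalue moves by $o(\eta)$, and the claim follows from the uniform continuity of $F$.

In case (ii), put for real $\phi\in C_c^\infty(\RR)$
\[
n_\phi(E)=\sum_j\phi\Big(\frac{\lambda_j-E}{\eta}\Big)=-\int\phi'(z)N(E+\eta z)\dd z .
\]
For $0\leq W\in C_c(I)$, real $\phi,\chi\in C_c^\infty(\RR)$ and either potential, we have
\begin{equation}\label{quadratic}
R^{-2}\int W(E/R^2)\,n_\phi(E)\,n_\chi(E)\dd E=\cM_R(F_R),
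\end{equation}
where $F_R(s,y)=\int W(s-R^{-d}z)\phi(z)\chi(z-y)\dd z$. The functions $F_R$ have a common compact support, and converge uniformly to $F_\infty(s,y)=W(s)\int\phi(z)\chi(z-y)\dd z$. For $U_R$, the expression \eqref{quadratic} thus tends to $\cM(F_\infty)$. By (ii), the two functions $n_\phi$ differ by $o(1)$ in $L^2(R^{-2}W(E/R^2)\dd E)$. The Cauchy-Schwarz inequality now gives $\cM_R^V(F_R)\to\cM(F_\infty)$. Non-negative choices of $\phi,\chi$ show that $\cM_R^V$ is bounded on compact sets, so we may replace $F_R$ by $F_\infty$. Every $F\in C_c(I\times\RR)$ is a uniform limit of linear combinations of functions $F_\infty$ with a common compact support.
\end{proof}

\section{Localisation in momentum}\label{sec:local}

We need the separation lemma of \cite{Bourgain,BM} uniformly for all translates of the lattice, and include a proof.

\begin{lem}\label{lem:chain}
There is $C_0=C_0(d)\geq1$ such that the following holds for all large $K$, all $\xi\in\RR^d$ and all $E\in\RR$. If $m_0,\dots,m_N\in\Lambda$ are distinct, with $|m_{i+1}-m_i|\leq K$ and $\big||\xi+m_i|^2-E\big|\leq K$ for all $i$, then $N\leq K^{C_0}$.
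\end{lem}

\begin{proof}
Let $S$ be the span of the vectors $m_i-m_0$. We show by induction that $N\leq K^{c_r}$ whenever $\dim S\leq r$, starting with $c_0=0$.

Suppose that $\dim S=r$ and $N\geq n:=\lfloor K^{c_{r-1}}\rfloor+1$. By the induction hypothesis the vectors $m_i-m_0$ with $i\leq n$ already span $S$. Choose a basis $v_1,\dots,v_r$ among them. Then $|v_i|\leq P:=nK$, and $\zeta=\xi+m_0$ satisfies $|2\zeta\cdot v_i|\leq2K+P^2$. Since $|v_1\wedge\dots\wedge v_r|\gg1$, the dual basis of $S$ consists of vectors of length $O(P^{r-1})$. The orthogonal projection $\pi$ onto $S$ therefore satisfies $|\pi\zeta|\ll P^{r+1}$. All points $\xi+m_i$ have the same component orthogonal to $S$, so $|\pi(\xi+m_i)|^2\leq|\pi\zeta|^2+2K$. Thus $|m_i-m_0|\ll P^{r+1}$ for every $i$, and $N\ll P^{d(r+1)}$.
\end{proof}

Until the end of Section \ref{sec:smooth} we set
\begin{equation}\label{parameters}
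\delta=\frac1{12d(2C_0+4)},\qquad L=R^\delta,\qquad B=L^{2C_0+3},\qquad B_1=BL ,
\end{equation}
so that $B_1^d=R^{1/12}$. We work with a real potential $U=U_R$ satisfying
\begin{equation}\label{trig}
\hat U(v)=0\quad(|v|>L),\qquad\sum_v|\hat U(v)|\leq L .
\end{equation}
All estimates are uniform in such $U$.

For $\xi\in\RR^d$, let $H(\xi)$ be the operator on $\ell^2(\Lambda)$ with matrix $|\xi+m|^2\delta_{mn}+\hat U(m-n)$. Let $H_B(\xi)$ be its compression to $\{|m|\leq B\}$. Denote by $\nu_\xi$ and $\mu_\xi$ the spectral measures of $H(\xi)$ and $H_B(\xi)$ in the basis vector $e_0$. Translation by $m\in\Lambda$ conjugates $H(\xi)$ to $H(\xi+m)$. Hence the eigenvalues of $H_\alpha$ with potential $U$ satisfy
\begin{equation}\label{trace}
\sum_j\delta_{\lambda_j}=\sum_\xi\nu_\xi .
\end{equation}
Since $\|Ue_0\|\leq L$, we have
\begin{equation}\label{second}
\int(\lambda-|\xi|^2)^2\dd\nu_\xi(\lambda)=\int(\lambda-|\xi|^2)^2\dd\mu_\xi(\lambda)\leq L^2 .
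\end{equation}
The vector $(H(\xi)-|\xi|^2)^ne_0$ is supported in $|m|\leq nL$, and so has norm $O_n(L^n(R+|\xi|)^n)$. Chebyshev's inequality gives, for every $n$,
\begin{equation}\label{tail}
\nu_\xi\big\{\lambda:\big|\lambda-|\xi|^2\big|>(R+|\xi|)^{3/2}\big\}\ll_n(R+|\xi|)^{-n/2}.
\end{equation}

\begin{lem}\label{lem:local}
Uniformly for $\xi\in\RR^d$ and $|t|\leq R^d$,
\[
\int\e(t\lambda)\dd\nu_\xi(\lambda)=\int\e(t\lambda)\dd\mu_\xi(\lambda)+O(R^{-\infty}).
\]
\end{lem}

\begin{proof}
Let $z=E+\ii R^{-d}$ with $E\in\RR$, and put $u=(H(\xi)-z)^{-1}e_0$. Then $\|u\|\leq R^d$. Call $m$ singular if $\big||\xi+m|^2-E\big|\leq2L$. If $m\neq0$ is not singular, the equation for $u$ shows that
\begin{equation}\label{maxprinciple}
|u(m)|\leq\tfrac12\max_{|n-m|\leq L}|u(n)| .
\end{equation}
Let $\cC$ consist of $0$ and all singular points that can be reached from $0$ through singular points by steps of length at most $L^2$. Put $\Omega=\{m:\dist(m,\cC)\leq L^2/2\}$. By Lemma \ref{lem:chain} with $K=L^2$, the set $\Omega$ lies in the ball of radius $B-L$.

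The vector $[U,1_\Omega]u$ involves only the values $u(n)$ with $|\dist(n,\cC)-L^2/2|\leq L$. Such $n$ have distance at least $L^2/2-L$ from $0$ and from every singular point. Iterating \eqref{maxprinciple}, we find $|u(n)|\leq2^{-L/4}R^d$. Therefore
\[
(H_B(\xi)-z)1_\Omega u=e_0+[U,1_\Omega]u=e_0+O(R^{-\infty})
\]
in $\ell^2$. It follows that the Stieltjes transforms of $\nu_\xi$ and $\mu_\xi$ at $z$ differ by $O(R^{-\infty})$, uniformly in $E$.

Taking imaginary parts, we see that the convolutions of $\nu_\xi$ and $\mu_\xi$ with the Cauchy distribution of width $R^{-d}$ have densities which differ by $O(R^{-\infty})$. By \eqref{second}, both have mass $O(R^{-n})$ at distance more than $R^n$ from $|\xi|^2$. Their $L^1$ distance is thus $O(R^{-\infty})$. The lemma follows, because the Fourier transform $\exp(-2\pi|t|R^{-d})$ of the Cauchy distribution is bounded below for $|t|\leq R^d$.
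\end{proof}

\section{Theta series with variable amplitude}\label{sec:theta}

Fix non-negative functions $W\in C_c^\infty(I)$ and $\psi\in C_c^\infty(\RR)$, and put $w(\xi)=W(|\xi|^2/R^2)$. Define
\begin{equation}
b(t,\xi)=\big\langle\e\big(t(H_B(\xi)-|\xi|^2)\big)e_0,e_0\big\rangle,\qquad
\Theta(t,\alpha)=\sum_\xi w(\xi)\,b(t,\xi)\,\e(t|\xi|^2).
\end{equation}
The Hermitian matrix $H_B(\xi)-|\xi|^2$ is an affine function of $\xi$, and its derivative in any unit direction has norm at most $2B$. Duhamel's formula and \eqref{second} give, for any such directional derivative $\partial$,
\begin{equation}\label{amplitude}
|\partial^nb(t,\xi)|\leq(4\pi B|t|)^n,\qquad|b(t,\xi)-1|\leq2\pi L|t| .
\end{equation}

With $\hat\psi(\tau)=\int\psi(y)\e(-\tau y)\dd y$, consider
\begin{equation}\label{defS}
S(\alpha)=\eta\int\hat\psi(\eta t)\,|\Theta(t,\alpha)|^2\dd t .
\end{equation}
Expanding the square gives $S=\sum_{v\in\Lambda}S_v$ with $S_v(\alpha)=\sum_\xi F_v(\xi)$, where
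\begin{align}
F_v(\xi)&=w(\xi)w(\xi+v)\iint\psi\Big(\frac{\lambda'-\lambda}{\eta}\Big)\dd\mu_{\xi+v}(\lambda')\dd\mu_\xi(\lambda)\label{Fpos}\\
&=\eta\int\hat\psi(\eta t)\,A_v(t,\xi)\,\e(tx_v(\xi))\dd t\label{Fosc}
\end{align}
and $A_v(t,\xi)=w(\xi)w(\xi+v)b(t,\xi+v)\overline{b(t,\xi)}$. The function $F_v$ is smooth, is supported in $|\xi|\leq3R$, and vanishes if $|v|>6R$.

Both representations will be used. If $|x_v(\xi)|\geq L$ and the integrand in \eqref{Fpos} is non-zero, then one of $|\lambda-|\xi|^2|$ and $|\lambda'-|\xi+v|^2|$ is at least $|x_v(\xi)|/3$. So \eqref{second} implies
\begin{equation}\label{pointwise}
0\leq F_v(\xi)\ll\frac{L^2}{L^2+x_v(\xi)^2}.
\end{equation}
On the other hand, \eqref{amplitude} and integration by parts give, for every $n$ and every $k\in\RR^d$,
\begin{equation}\label{parts}
\int A_v(t,\xi)\,\e\big(tx_v(\xi)-k\cdot\xi\big)\dd\xi\ll_nR^d\bigg(\frac{R^{-1}+B|t|}{|2tv-k|}\bigg)^n .
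\end{equation}

\section{Mean and variance}\label{sec:variance}

The aim of this section is the following estimate, where $W^2\otimes\psi$ is the function $W(s)^2\psi(y)$.

\begin{prop}\label{prop:L1}
We have
\[
\int_{\RR^d/\Lambda}\big|R^{-d}S(\alpha)-\cM(W^2\otimes\psi)\big|\dd\alpha\ll R^{-1/8}.
\]
\end{prop}

Write $S=S^\flat+S^\sharp$, where $S^\flat$ comprises the terms with $|v|\leq B_1$ and $S^\sharp$ the rest. The proposition follows from the next three lemmas and the Cauchy-Schwarz inequality.

\begin{lem}
$\displaystyle\int\Big|S^\flat(\alpha)-R^d\psi(0)\int W^2\varrho\dd s\Big|\dd\alpha\ll R^{d-1/3}$.
\end{lem}

\begin{proof}
For $v\neq0$, \eqref{unfold} and \eqref{pointwise} show that $S_v\geq0$ has mean $O(LR^{d-1}/|v|)$. The terms with $0<|v|\leq B_1$ thus contribute $O(B_1^dR^{d-1})$.

Now let $v=0$. Apart from a set of volume $O(B^dR^{d-1/2})$, every $\xi$ with $|\xi|\leq3R$ satisfies $|x_m(\xi)|\geq R^{1/2}$ for all $0<|m|\leq B$. Since $\|U\|\leq L$, the matrix $H_B(\xi)$ then has exactly one eigenvalue within $R^{1/2}/2$ of $|\xi|^2$. By \eqref{second} this eigenvalue has $\mu_\xi$-mass $1-O(L^2/R)$. Hence $F_0(\xi)=\psi(0)w(\xi)^2+O(L^2/R)$ for these $\xi$. It remains to note that $\sum_\xi w(\xi)^2=R^d\int W^2\varrho\dd s+O(R^{d-1})$.
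\end{proof}

\begin{lem}\label{lem:mean}
For $|v|>B_1$ we have $\int S_v\dd\alpha\ll R/|v|$. Moreover,
\[
\int S^\sharp\dd\alpha=R^d\,\hat\psi(0)\int W^2\varrho^2\dd s+O(R^{d-1/2}).
\]
\end{lem}

\begin{proof}
We integrate \eqref{Fosc} over $\xi$. If $|t|\geq L/(R|v|)$ and $k=0$, the quotient in \eqref{parts} is at most $1/L$. These $t$ contribute $O(R^{-\infty})$, and the same is true with $b$ replaced by $1$. For the remaining $t$, replacing $b$ by $1$ costs
\[
O\big(\eta R^dL\,(L/(R|v|))^2\big)=O(L^3/|v|^2),
\]
by \eqref{amplitude}. Up to this error, $\int F_v\dd\xi$ equals $\int w(\xi)w(\xi+v)\psi(x_v(\xi)/\eta)\dd\xi$.

Substitute $\xi=Rz-\frac12v+\frac{\eta y}{2|v|^2}v$ with $z\perp v$, so that $x_v(\xi)=\eta y$. Since $\eta R^{d-1}=R$, we obtain
\[
\int F_v\dd\xi=\hat\psi(0)\,\Phi(v/R)+O(L^3/|v|),\qquad
\Phi(u)=\frac1{2|u|}\int_{\RR^{d-1}}W\big(|z|^2+\tfrac14|u|^2\big)^2\dd z .
\]
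This proves the first claim. As $\Phi(u)\ll|u|^{-1}$ and $\nabla\Phi(u)\ll|u|^{-2}$, the sum over $B_1<|v|\leq6R$ equals $R^d\hat\psi(0)\int\Phi+O(B_1^dR^{d-1})$. Finally, $\int\Phi=\int W^2\varrho^2\dd s$, because both sides are equal to
\[
\iint W(|\xi|^2)\,W(|\xi'|^2)\,\delta_0(|\xi'|^2-|\xi|^2)\dd\xi\dd\xi' . \qedhere
\]
\end{proof}

\begin{lem}
The variance of $S^\sharp$ with respect to $\alpha$ is $O(R^{2d-1/4})$.
\end{lem}

\begin{proof}
In this proof $v$ runs over $B_1<|v|\leq6R$. The Fourier coefficients of $S_v$ are $\hat F_v(k)$, $k\in\cL$, so the variance equals
\[
\sum_{k\in\cL\setminus\{0\}}\Big|\sum_v\hat F_v(k)\Big|^2 .
\]
By \eqref{Fosc} we have $\partial^nF_v\ll_nR^{(d-1)n}$. Hence the terms with $|k|>R^d$ contribute $O(R^{-\infty})$.

Let $k\neq0$ and suppose that $\dist(v,\RR k)\geq B_1$. Then, for every $t$,
\[
|2tv-k|\geq2|t|B_1,\qquad|2tv-k|\geq\dist(k,\RR v)\geq\frac{|k|B_1}{6R}.
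\]
The quotient in \eqref{parts} is thus $O(1/L)$, and $\hat F_v(k)=O(R^{-\infty})$. For each $k$ there remain $O(RB_1^{d-1})$ vectors $v$. By the Cauchy-Schwarz inequality and Parseval's identity, the variance is
\begin{equation}\label{varbound}
\ll1+RB_1^{d-1}\sum_v\int S_v^2\dd\alpha\ll1+RB_1^{d-1}\sum_v\frac R{|v|}\sup_\alpha S_v(\alpha),
\end{equation}
where we have used Lemma \ref{lem:mean}.

By \eqref{pointwise}, $S_v(\alpha)$ is bounded by a constant times the largest number of points of $\Lambda+\alpha$ in a slab $\{|\xi|\leq3R,\ |x_v(\xi)-y|\leq L\}$. Such a slab has thickness at most one, so $S_v\ll R^{d-1}$. This can be improved for most $v$. Put $T=R^{1/(2d-1)}$. If $|v\cdot h|>L$ for all $h\in\Lambda$ with $0<|h|\leq T$, then the points in each slab are $T$-separated, and $S_v\ll(R/T)^{d-1}$. The other vectors $v$ lie in $O(T^d)$ slabs of thickness $O(L)$, and the sum of $R/|v|$ over them is $O(T^dLR^{d-1}\log R)$. The last sum in \eqref{varbound} is therefore
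\[
\ll R^{2d-1}\big(T^{1-d}+T^dR^{-1}L\log R\big)\ll R^{2d-4/3}L\log R .
\]
Since $B_1^{d-1}L\log R\ll B_1^d=R^{1/12}$, the lemma follows.
\end{proof}

\section{Smooth potentials}\label{sec:smooth}

\begin{prop}\label{prop:trig}
Let $U_R$ be real potentials which satisfy \eqref{trig} for all large $R$. Then $\cM_R^{U_R}\to\cM$ for almost every $\alpha$.
\end{prop}

\begin{proof}
The bound in Proposition \ref{prop:L1} is summable over the powers of $2$. Hence $R^{-d}S(\alpha)\to\cM(W^2\otimes\psi)$ for almost every $\alpha$, simultaneously for any countable family of pairs $(W,\psi)$.

By Lemma \ref{lem:local} and the rapid decay of $\hat\psi$, replacing $\mu$ by $\nu$ in \eqref{Fpos} changes $S$ by $O(R^{-\infty})$. By \eqref{trace}, the measure $\cM_R^{U_R}$ is also a double sum of integrals against $\nu_\xi\otimes\nu_{\xi'}$. In both expressions we may restrict each $\nu_\xi$ to $|\lambda-|\xi|^2|\leq(R+|\xi|)^{3/2}$, with error $O(R^{-\infty})$. Indeed, the total discarded mass is $O(R^{-\infty})$ by \eqref{tail}, and there are only $O(R^d)$ points with $|\xi|\leq3R$ and $O(R^d)$ eigenvalues below $10R^2$. After this restriction, $\lambda/R^2=|\xi|^2/R^2+O(R^{-1/2})$ whenever either side is bounded. Thus, if $J\subset I$ is a compact neighbourhood of the support of $W$,
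\begin{equation}\label{SversusM}
R^{-d}S=\cM_R^{U_R}(W^2\otimes\psi)+O\big(R^{-1/2}\cM_R^{U_R}(1_J\otimes\psi)\big)+o(1).
\end{equation}
In the same way $\cM_R^{U_R}(1_J\otimes\psi)\leq R^{-d}\tilde S+o(1)$, where $\tilde S$ is formed with a weight $\tilde W$ equal to one near $J$. For almost every $\alpha$ this is bounded, so the error in \eqref{SversusM} tends to zero. Letting $(W,\psi)$ run through a countable dense family completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The potentials $U_R=V_{\leq R^\delta}$ satisfy \eqref{trig}, and $\|V-U_R\|_\infty=O(R^{-\infty})$. Apply Proposition \ref{prop:trig}, Lemma \ref{lem:compare}(i) and Lemma \ref{lem:unfolding}.
\end{proof}

\section{The spectral shift}\label{sec:shift}

From now on $d\in\{2,3\}$, $V$ is as in Theorem \ref{thm:shift}, and $L$ is no longer given by \eqref{parameters}. We may assume that $p\leq2$. Put $a_v=|\hat V(v)|$ and $q=p/(p-1)$, and note that $q<3$ if $d=3$. By the Hausdorff-Young and H\"older inequalities, there is $0<\gamma<1/2$ such that
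\begin{equation}\label{HY}
\sum_va_v^q<\infty,\qquad\sum_{|v|\leq r}a_v^2\ll r^{4-d-2\gamma}\quad(r\geq1).
\end{equation}
For a symmetric set $\cA\subset\Lambda\setminus\{0\}$, let $V_\cA$ be the part of $V$ with frequencies in $\cA$. We will only need sets $\cA$ that are finite or have finite complement.

We denote by $\EE$ and $\PP$ the expectation and probability for $(\alpha,E)$ uniformly distributed in $\RR^d/\Lambda\times[R^2,9R^2]$, and ignore null sets. Let
\[
D(\xi)=|\xi|^2-E,\qquad\cB=\{\xi\in\RR^d:|\xi|\leq4R\}.
\]
Outside $\cB$ we have $D(\xi)\asymp R^2+|\xi|^2$. By \eqref{unfold}, for $\Psi\geq0$,
\begin{equation}\label{average}
\EE\sum_{\xi\in\cB}\Psi(\xi,D(\xi))\leq R^{-2}\int_\cB\int_{|t|\leq R^3}\Psi(\xi,t)\dd t\dd\xi .
\end{equation}

A \emph{width} is a bounded function $\Gamma\geq0$ on $\RR^d$ which vanishes outside $\cB$. Given a width, define the following operators on $\ell^2(\Lambda+\alpha)$:
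\begin{equation}
Q=|D|+\Gamma,\qquad J=D/Q,\qquad K(V)=Q^{-1/2}VQ^{-1/2}.
\end{equation}
The operator $K(V)$ is compact. Indeed, by Lemma \ref{lem:HS} below it is Hilbert-Schmidt for one width, and hence for all. Let $\ind$ denote the largest dimension of a subspace on which a self-adjoint operator is negative definite. Since $Q^{1/2}$ maps the form domain of $H_\alpha$ bijectively onto $\ell^2$, we have the Birman-Schwinger identity
\begin{equation}\label{index}
N_V(E)=\ind(J+K(V)).
\end{equation}
The index changes by at most $n$ under a perturbation of rank $n$, and is constant along a norm-continuous path of invertible self-adjoint operators.

\begin{lem}\label{lem:inertia}
Let $n(K)$ be the number of eigenvalues of $K$ of modulus at least $\frac12$. For every width,
\[
|N_V(E)-N_0(E)|\leq\#\{\xi\in\cB:|D(\xi)|\leq\Gamma(\xi)\}+n(K(V)).
\]
\end{lem}

\begin{proof}
Define $J'$ by replacing $J(\xi)$ with the sign of $D(\xi)$ wherever $|D(\xi)|\leq\Gamma(\xi)$. Then $|J'|\geq\frac12$. Define $K'$ by replacing the eigenvalues counted by $n(K(V))$ with zero. Then $\|K'\|<\frac12$, and so $\ind(J'+K')=\ind J'=N_0(E)$. The rank of $J+K(V)-J'-K'$ is at most the stated bound.
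\end{proof}

The natural width is suggested by second order perturbation theory. For any $\cA\subset\Lambda\setminus\{0\}$, put
\begin{equation}
\Gamma_\cA(\xi)=\sum_{v\in\cA}\frac{a_v^2}{a_v+|x_v(\xi)|},\qquad
T_\cA=\sum_{\xi\in\cB}f\big(\Gamma_\cA(\xi),D(\xi)\big),
\end{equation}
where terms with $a_v=0$ are omitted and
\[
f(g,t)=\min(1,g/|t|).
\]
The function $f$ is increasing and subadditive in $g$, so $T_\cA$ is increasing and subadditive in $\cA$.

\begin{lem}\label{lem:HS}
If $\cA$ is symmetric and $\Gamma\geq\Gamma_\cA$ on $\cB$, then $\|K(V_\cA)\|_\HS^2\ll T_\cA+R^{-\gamma}$.
\end{lem}

\begin{proof}
By symmetry,
\[
\|K(V_\cA)\|_\HS^2\leq2\sum_\xi\frac1{Q(\xi)}\sum_{\substack{v\in\cA\\Q(\xi+v)\geq Q(\xi)}}\frac{a_v^2}{Q(\xi+v)} .
\]
Let $\xi\in\cB$, and write $x=|x_v(\xi)|$. In the inner sum we have
\[
2Q(\xi+v)\geq Q(\xi)+Q(\xi+v)\geq x+\frac{a_v^2}{a_v+x}\geq\max(x,a_v).
\]
The inner sum is thus at most $4\Gamma_\cA(\xi)$, and the points of $\cB$ contribute at most $8T_\cA$. If $\xi\notin\cB$, then $Q(\xi+v)\geq Q(\xi)$ implies $Q(\xi+v)\gg R^2+|\xi+v|^2$. By \eqref{HY}, these points contribute
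\[
\ll\sum_v\sum_\xi\frac{a_v^2}{(R^2+|\xi|^2)(R^2+|\xi+v|^2)}\ll\sum_v\frac{a_v^2\log(R+|v|)}{(R+|v|)^{4-d}}\ll R^{-\gamma}.\qedhere
\]
\end{proof}

We record some simple bounds. If $g\geq R^{-30}$ and $a\geq R^{-10}$, then
\begin{equation}\label{logs}
\int f(g,t)\dd t\lesssim g,\qquad\int\frac{a^2}{a+|y|}\dd y\lesssim a^2,
\end{equation}
where the integrals are over any interval of length $O(R^3)$. Let $\cA_0$ be the set of $v\neq0$ with $|v|>10R$ or $a_v\leq R^{-10}$. Since $x_v\geq|v|^2/5$ on $\cB$ when $|v|>10R$, \eqref{HY} gives
\begin{equation}\label{A0}
\Gamma_{\cA_0}(\xi)\ll R^{2-d-2\gamma}\qquad(\xi\in\cB).
\end{equation}
Together with \eqref{logs} this yields
\begin{equation}\label{meanwidth}
R^{-2}\int_\cB\Gamma_{\Lambda\setminus\{0\}}\dd\xi\lesssim R^{-2\gamma}+R^{d-3}\sum_{0<|v|\leq10R}\frac{a_v^2}{|v|}\ll
\begin{cases}R^{-2\gamma}&(d=2)\\1&(d=3).\end{cases}
\end{equation}

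\section{Dimension two}\label{sec:two}

\begin{proof}[Proof of Theorem \ref{thm:shift} for $d=2$]
Let $\sigma=N_V(E)-N_0(E)$ and $\cA=\Lambda\setminus\{0\}$. First take $\Gamma=\Gamma_\cA$ on $\cB$. Lemmas \ref{lem:inertia} and \ref{lem:HS} give $|\sigma|\ll T_\cA+R^{-\gamma}$. By \eqref{average}, \eqref{logs} and \eqref{meanwidth},
\begin{equation}\label{first2}
\EE|\sigma|\ll R^{-\gamma}.
\end{equation}

Next take $\Gamma=1$ on $\cB$. The Kato-Seiler-Simon inequality states that, for $s\geq2$, the product of a multiplication operator $g_1$ and a Fourier multiplier $g_2$ has Schatten $s$-norm at most $\|g_1\|_{L^s}\|g_2\|_{\ell^s}$. (It follows by interpolation between $s=2$ and $s=\infty$; cf.\ \cite[Theorem 4.1]{Simon}.) We apply it to $|V|^{1/2}Q^{-1/2}$ with $s=2p$, and find $n(K(V))\ll\sum_\xi Q(\xi)^{-p}$. Lemma \ref{lem:inertia} now gives
\[
|\sigma|\ll1+\sum_{k\in\ZZ}\frac{n_k}{(1+|k|)^p},\qquad n_k=\#\{\xi\in\cB:|D(\xi)-k|\leq1\}.
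\]
By Lemma \ref{lem:lattice}(i), a line contains $O(1)$ of the points counted by $n_k$. So $n_k^3$ is bounded by a constant times the total number of single points, pairs $\xi,\xi+v$ of distinct points, and non-collinear triples $\xi,\xi+v,\xi+v'$. In these we have $|x_v(\xi)|,|x_{v'}(\xi)|\leq2$. By \eqref{average} and Lemma \ref{lem:lattice}(iii),
\[
\EE\,n_k^3\ll R^{-2}\bigg(R^2+\sum_{0<|v|\leq8R}\frac R{|v|}+\sum_{\substack{|v|,|v'|\leq8R\\v\wedge v'\neq0}}\frac1{|v\wedge v'|}\bigg)\lesssim1,
\]
uniformly in $k$. As $p>1$, it follows that $\EE|\sigma|^3\lesssim1$. With \eqref{first2} and the Cauchy-Schwarz inequality we conclude that $\EE\,\sigma^2\lesssim R^{-\gamma/2}$.
\end{proof}

\section{Moment bounds in dimension three}\label{sec:moments}

For $d=3$ the bound \eqref{meanwidth} is not small, and we treat low and high frequencies separately. We write $v_*$ for the primitive lattice vector in the direction of $v$.

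\subsection{Low frequencies}
Let $L=R^\epsilon$ with fixed $0<\epsilon<1/2$. Put $M=L^4$ and
\begin{equation}
G_L(\xi)=\max_{\substack{u\in\Lambda\\0<|u|\leq L}}\frac{M^2}{M+|x_u(\xi)|},\qquad
n_L=\#\{\xi\in\cB:|D(\xi)|\leq2G_L(\xi)\}.
\end{equation}

\begin{lem}\label{lem:schur}
If $\Gamma\geq G_L$ on $\cB$, then $\|K(V_{\leq L})\|\leq\frac14$.
\end{lem}

\begin{proof}
Let $0<|u|\leq L$. Put $x=|x_u(\xi)|=|x_{-u}(\xi+u)|$ and $g=M^2/(M+x)$. If $\xi$ and $\xi+u$ lie in $\cB$, then both $Q(\xi)$ and $Q(\xi+u)$ are at least $g$, and one of them is at least $g+x/2\geq(M+x)/4$. Otherwise both are at least $R^2\geq M$. In either case $Q(\xi)Q(\xi+u)\geq M^2/4$. By Schur's test the norm is at most $2M^{-1}\sum_{|u|\leq L}a_u\ll L^{-1}$.
\end{proof}

\begin{lem}\label{lem:third}
$(\EE\,n_L^3)^{1/3}\ll L^{15}$.
\end{lem}

\begin{proof}
By dyadic decomposition, $n_L$ is at most a sum of $O(L^3\log R)$ quantities
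\[
n=\#\{\xi\in\cB:|x_u(\xi)|\leq Y,\ |D(\xi)|\leq Z\},
\]
with $0<|u|\leq L$, $Y\geq M$ and $YZ=4M^2$. It suffices to prove that $\EE\,n^3\lesssim L^{33}$.

Write $\bar\xi=u_*\times\xi$. The image $\bar\Lambda$ of $\Lambda$ is a planar lattice with minimal distance $\gg1$. Let $\bar n$ be the number of distinct images of the points counted by $n$. Since $Z\leq4M$, Lemma \ref{lem:lattice}(i) gives $n\ll L^2\bar n$. The difference $v$ of two of our points satisfies $|u\cdot v|\leq Y$ and $|\bar v|\leq8RL$, and each value of $\bar v$ arises from $O(Y)$ such $v$. We count triples of images by means of \eqref{average}.

Triples of equal images contribute $\ll R^{-2}Z\cdot R^2Y=YZ$ to $\EE\,\bar n^3$.

Consider collinear triples whose images are not all equal. For given $v$ with $\bar v\neq0$, the set of $\xi\in\cB$ with $|x_u(\xi)|\leq Y$ and $|x_v(\xi)|\leq2Z$ has volume $O(RYZ/|\bar v|)$. There are $O(RL/|\bar v_*|)$ choices for the third image, where $\bar v_*$ is primitive in $\bar\Lambda$. By Lemma \ref{lem:lattice}(iii) these triples contribute
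\[
\ll R^{-2}Z\sum_{\bar v}Y\cdot\frac{RYZ}{|\bar v|}\cdot\frac{RL}{|\bar v_*|}\lesssim L(YZ)^2 .
\]

For non-collinear triples, with differences $v$ and $v'$, the corresponding volume is $O(YZ^2/|\det(u,v,v')|)$. Moreover $|\bar v\wedge\bar v'|\leq L|\det(u,v,v')|$. By Lemma \ref{lem:lattice}(iii) these triples contribute
\[
\ll R^{-2}Z\sum_{\bar v,\bar v'}Y^2\cdot\frac{LYZ^2}{|\bar v\wedge\bar v'|}\lesssim L^3(YZ)^3 .
\]
As $YZ=4L^8$, we obtain $\EE\,\bar n^3\lesssim L^{27}$, as required.
\end{proof}

\subsection{High frequencies}
We write $\Gamma_{>L}$ and $T_{>L}$ for $\Gamma_\cA$ and $T_\cA$ with $\cA=\{|v|>L\}$.

\begin{lem}\label{lem:level}
Let $R^{-10}\leq a\ll1$. Let $\cA$ be a set of $n\geq1$ vectors $v$ with
\[
a_v\leq a,\qquad|v|\leq10R,\qquad r/2<|v|\leq r,\qquad r_*/2<|v_*|\leq r_* ,
\]
and put $\theta=an^{1/3}$. Then $\EE\,T_\cA^2\lesssim\theta^2+\theta^4$. If $n=1$, then also $\EE\,T_\cA^2\lesssim1/r$.
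\end{lem}

\begin{proof}
Put $g(y)=a^2/(a+|y|)$ and $G(\zeta)=\sum_{v'\in\cA}g(x_{v'}(\zeta))$, so that $G\geq\Gamma_\cA$. By subadditivity,
\[
T_\cA^2\leq\sum_{v\in\cA}\sum_{\xi\in\cB}f\big(g(x_v(\xi)),D(\xi)\big)\sum_{h}f\big(G(\xi+h),D(\xi)+x_h(\xi)\big),
\]
where $h$ runs over the vectors of $\Lambda$ with $|h|\leq8R$. We apply \eqref{average}, and slice $\cB$ into the discs $\Sigma=\{\xi\in\cB:x_v(\xi)=y\}$. In view of \eqref{logs},
\begin{equation}\label{reduction}
\EE\,T_\cA^2\lesssim\frac{na^2}r\sup_{v,y,t}\mathcal I,\qquad
\mathcal I=R^{-2}\sum_h\int_\Sigma f\big(G(\xi+h),t+x_h(\xi)\big)\dd\xi,
\end{equation}
where $\mathrm d\xi$ now denotes area. Fix $v,y,t$. We divide $\mathcal I$ into four parts.

\smallskip
\emph{(a) The terms with $h\in\RR v$.} We use $G\leq an$. By Lemma \ref{lem:lattice}(i) these terms contribute
\[
\ll\sum_{i\geq0}2^{-i}\big(1+\sqrt{2^ian}/r_*\big)\ll1+\sqrt{an}/r_* .
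\]

For all other $h$, put $h_\perp=\dist(h,\RR v)=|v\wedge h|/|v|\gg1/R$. On $\Sigma$ the function $x_h$ is affine, with gradient of length $2h_\perp$. So for any constant $g_0\geq R^{-30}$,
\begin{equation}\label{disc}
R^{-2}\int_\Sigma f(g_0,t+x_h(\xi))\dd\xi\lesssim\frac{g_0}{Rh_\perp}.
\end{equation}
We split the sum over $v'$ defining $G(\xi+h)$ according to the position of $v'$ relative to the plane $\Pi$ spanned by $v$ and $h$.

\smallskip
\emph{(b) The terms with $v'\in\RR v$.} There are $O(\min(n,r))$ such $v'$. For each of them, $x_{v'}(\xi+h)=c+2h\cdot v'$ on $\Sigma$, with $c$ independent of $\xi$ and $h$. Partition $\RR^3$ into tubes parallel to $v$ whose cross sections are unit squares. In one tube there are $O(1)$ vectors $h$ for which $c+2h\cdot v'$ lies in a given unit interval. The sum of $g(c+2h\cdot v')$ over a tube is therefore $\lesssim a$. The sum over all tubes of the maximum of $1/(Rh_\perp)$ is $O(1)$. By \eqref{disc} the contribution is $\lesssim a\min(n,r)$.

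\smallskip
\emph{(c) The terms with $v'\in\Pi\setminus\RR v$.} Let $N$ be the covolume of $\Lambda\cap\Pi$. If such a $v'$ exists, then $1\ll N\leq r_*^2\ll r^2$. The lattice $\Lambda\cap\Pi$ has a primitive vector of length $O(N^{1/2})$. Its points of length at most $r$ thus lie on $O(rN^{-1/2})$ parallel lines. By Lemma \ref{lem:lattice}(i), the sum of $g(x_{v'}(\zeta))$ over the lattice points $v'$ of any line is $O(a)$, uniformly in $\zeta$. This part of $G$ is therefore $O(arN^{-1/2})$.

The vectors $h\in\Pi\setminus\RR v$ lie on lines with $h_\perp=jN/|v_*|$, $1\leq j\ll R^2$, each of which contains $O(R/|v_*|)$ of them. Hence the sum of $1/(Rh_\perp)$ over these $h$ is $\lesssim1/N$. By \eqref{disc}, the plane $\Pi$ contributes $\lesssim arN^{-3/2}$.

The primitive normal of $\Pi$ in $\cL$ has length $N$, and belongs to the planar lattice $\cL\cap v^\perp$ of covolume $|v_*|$. By Lemma \ref{lem:lattice}(ii), the number of planes with $N\leq N_0$ is $O(1+N_0^2/r_*)$. Since $1\ll N\leq r_*^2$, dyadic summation gives $\sum_\Pi N^{-3/2}\ll1$. The total contribution is $\lesssim ar$.

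\smallskip
\emph{(d) The terms with $v'\notin\Pi$.} The functions $x_h(\xi)$ and $x_{v'}(\xi+h)$ are coordinates on $\Sigma$, with Jacobian $4|\det(v,v',h)|/|v|$. By \eqref{logs}, the pair $(v',h)$ contributes
\[
\lesssim\frac{a^2r}{R^2|\det(v,v',h)|}.
\]
Let $N'$ be the covolume of $\Lambda\cap(\RR v+\RR v')$. Then $\det(v,v',h)=j|v\wedge v'|/N'$ with an integer $0<|j|\ll R^3$. By Lemma \ref{lem:lattice}(ii), each $j$ occurs for $O(R^2/N')$ vectors $h$. The sum over $h$ is thus $\lesssim a^2r/|v\wedge v'|$.

The convex set $\{z:|z|\leq r,\ |v\wedge z|\leq Z\}$ has volume $O(Z^2/r)$, and its sections by planes containing $\RR v$ have area $O(Z)$. We apply Lemma \ref{lem:lattice}(ii) in the span of its lattice points, and find that $O(Z+Z^2/r)$ of them lie outside $\RR v$. Summing over dyadic $Z$, we get
\[
\sum_{v'\in\cA\setminus\RR v}\frac1{|v\wedge v'|}\ll\sum_Z\frac{\min(n,Z+Z^2/r)}Z\lesssim1+\sqrt{n/r}.
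\]
The contribution is $\lesssim a^2r(1+\sqrt{n/r})$.

\smallskip
We insert (a)--(d) in \eqref{reduction}:
\[
\EE\,T_\cA^2\lesssim\frac{a^2n}r+\frac{a^{5/2}n^{3/2}}{rr_*}+a^3n+a^4n\big(1+\sqrt{n/r}\big).
\]
There are $O(r_*^3)$ possible vectors $v_*$, each with $O(r/r_*)$ multiples in $\cA$. So $n\ll rr_*^2$, which implies $n^{1/3}\ll r$ and $n^{2/3}\ll rr_*$. The four terms are therefore $O(\theta^2)$, $O(\theta^{5/2})$, $O(\theta^3)$ and $O(\theta^4)$. If $n=1$, then (c) and (d) are absent and $\mathcal I\lesssim1$.
\end{proof}

\begin{prop}\label{prop:high}
There is $0<\beta\leq\gamma$ such that, for every fixed $0<\epsilon<1$ and $L=R^\epsilon$,
\[
(\EE\,T_{>L}^2)^{1/2}\ll L^{-\beta}.
\]
\end{prop}

\begin{proof}
We divide the frequencies into three classes and use Minkowski's inequality.

For those in $\cA_0$, put $g_0=R^{-1-2\gamma}$. By \eqref{A0}, \eqref{average} and \eqref{logs},
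\[
\EE\,T_{\cA_0}^2\lesssim R^{-2}g_0\bigg(R^3+\sum_{0<|h|\leq8R}\frac{R^2g_0}{|h|}\bigg)\ll R^{-2\gamma}.
\]

By \eqref{HY}, there are $O(L^{1/4})$ further frequencies with $a_v>L^{-1/12}$. We apply the case $n=1$ of Lemma \ref{lem:level} to each of them. Together they contribute $\lesssim L^{1/4}L^{-1/2}$ to the norm.

The remaining frequencies fall into $O(\log^3R)$ sets as in Lemma \ref{lem:level}, on each of which $a/2<a_v\leq a$, with $a\ll L^{-1/12}$. By \eqref{HY} we have $n\ll a^{-q}$, and so $\theta\ll a^{1-q/3}\ll L^{-(3-q)/36}$.

We may thus take $\beta=\frac12\min\{\gamma,(3-q)/36\}$.
\end{proof}

\section{Singular potentials}\label{sec:singular}

Let $d=3$, $L_0=R^\kappa$, $U=V_{\leq L_0}$ and $\sigma=N_V(E)-N_U(E)$.

\begin{prop}\label{prop:wegner}
With $L=L_0^{\beta/30}$, we have $\PP(\sigma\neq0)\ll L^{-\beta}$.
\end{prop}

\begin{proof}
Take $\Gamma=G_L+\Gamma_{>L}$ on $\cB$, and note that $\Gamma$ does not depend on $E$. By Lemma \ref{lem:HS} and Proposition \ref{prop:high},
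\[
\EE\|K(V_{>L})\|^2\ll L^{-\beta},\qquad\EE\|K(V_{>L_0})\|^2\ll L_0^{-\beta}=L^{-30}.
\]
By Markov's inequality and Lemma \ref{lem:schur}, outside an event of probability $O(L^{-\beta})$ we have
\begin{equation}\label{event1}
\|K(V)\|\leq\tfrac12,\qquad\|K(V_{>L_0})\|\leq L^{-14}.
\end{equation}

Let $\phi_j$ be orthonormal eigenvectors of $H_\alpha$ with potential $V$. Then
\[
\|\Gamma^{1/2}(H_\alpha-E)^{-1}\Gamma^{1/2}\|\leq\sum_j\frac{\langle\Gamma\phi_j,\phi_j\rangle}{|\lambda_j-E|},\qquad
\sum_j\langle\Gamma\phi_j,\phi_j\rangle=\sum_\xi\Gamma(\xi).
\]
By \eqref{weyl}, the event that $E$ is within $R^{-10}$ of an eigenvalue has probability $O(R^{-9})$. On its complement we integrate first over $E$ and then over $\alpha$. By \eqref{meanwidth} and the definition of $G_L$, the resulting mean of the norm is
\[
\lesssim R^{-2}\int_\cB\Gamma\dd\xi\lesssim L^3M^2+1\ll L^{11}.
\]
Outside an event of probability $O(L^{-1})$ we therefore have
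\begin{equation}\label{event2}
\|\Gamma^{1/2}(H_\alpha-E)^{-1}\Gamma^{1/2}\|\leq L^{13}.
\end{equation}

Assume \eqref{event1} and \eqref{event2}. Put $A=J+K(V)$, $P=\Gamma/Q$ and $\tilde A=A+\ii P$. The operator $A$ is a compact perturbation of the identity, and it is invertible because $E$ is not an eigenvalue. Since $|J+\ii P|\geq2^{-1/2}$, we have $\|\tilde A^{-1}\|\leq5$. Two applications of the resolvent identity give
\[
A^{-1}=\tilde A^{-1}+\ii\tilde A^{-1}P\tilde A^{-1}-\tilde A^{-1}PA^{-1}P\tilde A^{-1}.
\]
Here $0\leq P\leq1$, and $P^{1/2}A^{-1}P^{1/2}$ is the operator in \eqref{event2}. Thus $\|A^{-1}\|\ll L^{13}$. By \eqref{event1}, the operator $A-sK(V_{>L_0})$ is invertible for all $s\in[0,1]$. Its index is constant, and \eqref{index} gives $\sigma=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shift} for $d=3$]
Let $L$ be as in Proposition \ref{prop:wegner}, and put $L_1=L^{\beta/100}$. Take $\Gamma=G_{L_1}+\Gamma_{>L_1}$ on $\cB$. By Lemma \ref{lem:schur},
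\[
n(K(V))\leq16\|K(V_{>L_1})\|_\HS^2,\qquad n(K(U))\leq16\|K(U_{>L_1})\|_\HS^2 .
\]
Furthermore, at most $n_{L_1}+2T_{>L_1}$ points satisfy $|D|\leq\Gamma$. Applying Lemmas \ref{lem:inertia} and \ref{lem:HS} to both $V$ and $U$, we obtain
\[
|\sigma|\ll n_{L_1}+T_{>L_1}+R^{-\gamma}.
\]
H\"older's inequality, Lemma \ref{lem:third} and Propositions \ref{prop:high} and \ref{prop:wegner} now give
\[
\EE\,\sigma^2\ll(\EE\,n_{L_1}^3)^{2/3}\,\PP(\sigma\neq0)^{1/3}+L_1^{-2\beta}
\ll L_1^{30}L^{-\beta/3}+L_1^{-2\beta}=L^{-\beta/30}+L_1^{-2\beta}.
\]
Both terms are negative powers of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
Adding a constant to $V$ translates $\cM_R^V$ by $O(R^{-2})$ in the first variable. In proving $\cM_R^V\to\cM$ we may therefore assume that $\hat V(0)=0$.

Let $U_R$ be the potential of Theorem \ref{thm:shift} with $\kappa=\delta/4$, where $\delta$ is given by \eqref{parameters}. The Fourier coefficients of $V$ are bounded, so $\sum_v|\hat U_R(v)|\ll R^{3\delta/4}$, and \eqref{trig} holds for large $R$. By Proposition \ref{prop:trig}, $\cM_R^{U_R}\to\cM$ for almost every $\alpha$. The bound in Theorem \ref{thm:shift} is summable over the powers of $2$, so condition (ii) of Lemma \ref{lem:compare} holds for almost every $\alpha$. For these $\alpha$ we have $\cM_R^V\to\cM$, and Lemma \ref{lem:unfolding} yields \eqref{ppc}.
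\end{proof}

\appendix

\section{Lattice point estimates}

\begin{lem}\label{lem:lattice}\
\begin{enumerate}
\item[(i)] Let $\zeta,v\in\RR^d$ with $v\neq0$, and let $c\in\RR$, $Z>0$. The number of $j\in\ZZ$ with $\big||\zeta+jv|^2-c\big|\leq Z$ is $O(1+\sqrt Z/|v|)$.
\item[(ii)] If a symmetric convex body in $\RR^k$ contains $k$ independent points of a lattice $\Lambda'$, then it contains $O_k(\operatorname{vol}/\operatorname{covol}\Lambda')$ points of $\Lambda'$, where $\operatorname{vol}$ is its volume.
\item[(iii)] Let $\Lambda'$ be a planar lattice with minimal distance at least $c>0$, and let $P\geq2$. With $v,v'$ running over the non-zero vectors of $\Lambda'$ of length at most $P$,
\[
\sum_{v\wedge v'\neq0}\frac1{|v\wedge v'|}\ll_cP^2\log P,\qquad\sum_v\frac1{|v||v_*|}\ll_c(\log P)^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) The set of $s\in\RR$ with $|s^2-c'|\leq Z$ consists of at most two intervals of length $O(\sqrt Z)$.

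(ii) Blichfeldt's inequality \cite{Blichfeldt} bounds the number of points by $k!\operatorname{vol}/\operatorname{covol}\Lambda'+k$. The body contains a lattice cross-polytope, so $\operatorname{vol}/\operatorname{covol}\Lambda'\geq2^k/k!$.

(iii) Fix $v=mv_*$. The vectors $v'$ lie on lines parallel to $v$, indexed by integers $0<|j|\ll P^2$. The $j$th line contains $O(P/|v_*|)$ of them, and on it $|v\wedge v'|\gg m|j|$. The sum over $v'$ is thus $O(|v|^{-1}P\log P)$, and $\sum_v|v|^{-1}\ll P$. The second sum is at most $\sum_{m\ll P}m^{-1}\sum_{v_*}|v_*|^{-2}\ll(\log P)^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLM} D. Bambusi, B. Langella and R. Montalto, Spectral asymptotics of all the eigenvalues of Schr\"odinger operators on flat tori, arXiv:2007.07865.

\bibitem{BT} M.V. Berry and M. Tabor, Level clustering in the regular spectrum, Proc. Roy. Soc. London A 356 (1977), 375--394.

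\bibitem{BM} M. Berti and A. Maspero, Long time dynamics of Schr\"odinger and wave equations on flat tori, arXiv:1811.06714.

\bibitem{Blichfeldt} H.F. Blichfeldt, Notes on geometry of numbers, Bull. Amer. Math. Soc. 27 (1921), 150--153.

\bibitem{BL} V. Blomer and J. Li, Correlations of values of random diagonal forms, Int. Math. Res. Not. (2023).

\bibitem{Bourgain} J. Bourgain, Quasi-periodic solutions of Hamiltonian perturbations of 2D linear Schr\"odinger equations, Ann. of Math. 148 (1998), 363--439.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori, Ann. of Math. 161 (2005), 679--725.

\bibitem{FKT} J. Feldman, H. Kn\"orrer and E. Trubowitz, The perturbatively stable spectrum of a periodic Schr\"odinger operator, Invent. Math. 100 (1990), 259--300.

\bibitem{Friedlander} L. Friedlander, On the spectrum of the periodic problem for the Schr\"odinger operator, Comm. Partial Differential Equations 15 (1990), 1631--1647.

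\bibitem{GM} J. Griffin and J. Marklof, Quantum transport in a low-density periodic potential: homogenisation via homogeneous flows, Pure Appl. Anal. 1 (2019), 571--614.

\bibitem{Karpeshina} Yu. Karpeshina, Perturbation theory for the Schr\"odinger operator with a periodic potential, Lecture Notes in Math. 1663, Springer, 1997.

\bibitem{Kendall} D.G. Kendall, On the number of lattice points inside a random oval, Quart. J. Math. 19 (1948), 1--26.

\bibitem{KMW} W. Kim, J. Marklof and M. Welsh, Values of ternary quadratic forms at integers and the Berry-Tabor conjecture for 3-tori, arXiv:2601.03209.

\bibitem{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, Quantitative equidistribution and the local statistics of the spectrum of a flat torus, J. Anal. Math. 151 (2023), 181--234.

\bibitem{Lutsko} C. Lutsko, Poissonian pair correlation for the three-particle Sutherland model, arXiv:2609.03112.

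\bibitem{MM} G. Margulis and A. Mohammadi, Quantitative version of the Oppenheim conjecture for inhomogeneous quadratic forms, Duke Math. J. 158 (2011), 121--160.

\bibitem{M03} J. Marklof, Pair correlation densities of inhomogeneous quadratic forms, Ann. of Math. 158 (2003), 419--471.

\bibitem{M02} J. Marklof, Pair correlation densities of inhomogeneous quadratic forms II, Duke Math. J. 115 (2002), 409--434; correction, ibid. 120 (2003), 227--228.

\bibitem{MCAJ} E.R. Mucciolo, R.B. Capaz, B.L. Altshuler and J.D. Joannopoulos, Manifestation of quantum chaos in electronic band structures, arXiv:cond-mat/9404005.

\bibitem{Sarnak} P. Sarnak, Values at integers of binary quadratic forms, in: Harmonic analysis and number theory, CMS Conf. Proc. 21, Amer. Math. Soc., 1997, 181--203.

\bibitem{Simon} B. Simon, Trace ideals and their applications, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{SV} A. Str\"ombergsson and P. Vishe, An effective equidistribution result for $\mathrm{SL}(2,\RR)\ltimes(\RR^2)^{\oplus k}$ and application to inhomogeneous quadratic forms, J. London Math. Soc. 102 (2020), 143--204.

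\bibitem{VK1} J.M. VanderKam, Pair correlation of four-dimensional flat tori, Duke Math. J. 97 (1999), 413--438.

\bibitem{VK2} J.M. VanderKam, Correlations of eigenvalues on multi-dimensional flat tori, Comm. Math. Phys. 210 (2000), 203--223.

\bibitem{Wegner} F. Wegner, Bounds on the density of states in disordered systems, Z. Phys. B 44 (1981), 9--15.

\end{thebibliography}

\end{document}
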